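\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Kor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{Suslin's completion theorem for projective modules over arbitrary commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $P$ be a finitely generated projective module of constant positive rank over an arbitrary commutative ring $R$. We prove that there is an integer $N$, depending only on the rank and the number of generators of $P$, such that every epimorphism $P\oplus R\to R$ of the form $(a_0,a_R^N)$ can be completed to an automorphism. Hence stably isomorphic projective modules become isomorphic after finitely many roots are extracted. If $R$ contains a root of $X^2+1$ or of $X^2+X+1$ and $P$ has rank $r\geq 2$, we also classify the epimorphisms $P\oplus R\to R$ up to elementary automorphisms and power operations by the weight $r+1$ part of $K_1(R)\otimes\Q$. No hypothesis on dimension or regularity is made, and $R$ need not contain a field.
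\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem about projective modules is to understand how far an isomorphism $P\oplus R\cong Q\oplus R$ is from implying $P\cong Q$. Most known answers require the rank of $P$ to be close to the dimension of $R$. A striking exception is Suslin's theorem that, over any commutative ring, a unimodular row of the form $(a_1,\dots,a_r,a_{r+1}^{r!})$ is a row of a matrix of determinant $1$ (cf. \cite{S}). It concerns free modules only. In this paper we prove its analogue for all projective modules, and we determine what survives of a unimodular element when one of its coordinates is raised to high powers.

Let us first recall where the question comes from. Fasel, Rao and Swan proved in \cite{FRS} that $R^{d-1}$ is cancellative if $R$ is a normal affine algebra of dimension $d\geq 4$ over an algebraically closed field in which $(d-1)!$ is invertible. In \cite{Sy2}, Syed extended their method to certain non-free modules. The method rests on four ingredients:

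\begin{itemize}
\item[1)] A completion theorem for unimodular elements in which one coordinate is a high power.
\item[2)] A $K$-theoretic invariant, the Vaserstein symbol, which classifies unimodular elements up to elementary automorphisms.
\item[3)] A sum formula, which says that raising a coordinate to the $n$-th power multiplies this invariant by $n$.
\item[4)] The divisibility of the group in which the invariant lies.
\end{itemize}

Ingredient 4) is special to the rings under consideration. Syed obtained 1) for modules of rank $2$ with trivial determinant in \cite{Sy1}, and he singled out its analogue in higher rank as the missing step in \cite{Sy2}. His versions of 2) and 3) also concern rank $2$; he uses 2) in dimension $3$ and proves 3) for smooth algebras over a field.

We denote by $Um(P\oplus R)$ the set of epimorphisms $a=(a_0,a_R):P\oplus R\to R$ and by $\pi=(0,1)$ the projection. We put $a^{[m]}=(a_0,a_R^m)$. Our first result gives 1) in full generality (cf. Theorem \ref{completion}):

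\medskip\noindent
\textbf{Theorem 1.} For all $M\geq r\geq 1$ there is an integer $N\geq 1$ with the following property. If $R$ is a commutative ring, $P$ is a projective $R$-module of rank $r$ generated by $M$ elements and $a\in Um(P\oplus R)$, then $a^{[N]}=\pi\varphi$ for some $\varphi\in SL(P\oplus R)$.

\medskip
If $R$ is Noetherian of dimension $d$, then Forster's bound allows $M=r+d$. As a consequence we obtain a cancellation theorem in all ranks (cf. Corollary \ref{cancel}):

\medskip\noindent
\textbf{Theorem 2.} Let $R$ be a commutative ring. Stably isomorphic finitely generated projective $R$-modules become isomorphic after finitely many successive extensions of the form $A\subset A[x]/(x^N-a)$. If every element of $R$ has an $N$-th root for every $N$, then every finitely generated projective $R$-module is cancellative.

\medskip
Next we show that 2) and 3) hold in every rank $\geq 2$ and every dimension, provided one works up to powers. Let $E(P\oplus R)$ be the group generated by the elementary automorphisms, and let $K_j(R)^{(n)}\subset K_j(R)\otimes\Q$ be the eigenspace of weight $n$ for the Adams operations. We prove (cf. Lemma \ref{invariant} and Theorem \ref{classification}):

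\medskip\noindent
\textbf{Theorem 3.} Let $R$ be a commutative ring containing a root of $X^2+1$ or of $X^2+X+1$, and let $P$ be a projective $R$-module of rank $r\geq 2$. There is a natural map
\[
c:Um(P\oplus R)/E(P\oplus R)\to K_1(R)^{(r+1)}
\]
with the following properties:
\begin{itemize}
\item[(a)] $c(a_0,xy)=c(a_0,x)+c(a_0,y)$.
\item[(b)] $c(a)=c(b)$ if and only if $a^{[N]}$ and $b^{[N]}$ lie in the same $E(P\oplus R)$-orbit for some $N\geq 1$.
\item[(c)] Every element of $K_1(R)^{(r+1)}$ has a positive multiple in the image of $c$.
\end{itemize}

In particular, over such rings the generalized Vaserstein symbol determines a unimodular element up to powers in every dimension (cf. Corollary \ref{vaserstein}). There is a companion statement for matrices (cf. Theorem \ref{matrices}):

\medskip\noindent
\textbf{Theorem 4.} Let $R$ be as in Theorem 3 and let $n\geq 3$. The kernel of $SL_n(R)/E_n(R)\to K_1(R)$ is a torsion group, and the image spans $\bigoplus_{j=2}^nK_1(R)^{(j)}$ over $\Q$.

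\medskip
We now discuss related work. The closest is that of Asok, Fasel and Hopkins \cite{AFH}. Following Serre \cite{Se}, they used Suslin's matrices to show that, over a field which is not formally real, $SL_n$ is rationally a product of motivic spheres and these spheres are rationally motivic Eilenberg--Mac Lane spaces. The idea of decomposing $SL_n$ by Suslin's matrices is theirs, and over such fields their theorem can replace our Theorem \ref{rational}. Their proof depends on Morel's theory of $\A^1$-homotopy sheaves \cite{Mo}, which needs a base field. The new point here is an argument which makes no use of that theory and works over rings of integers. It combines a computation with elementary $2\times 2$-matrices with a telescope construction. A transfer argument then removes the root of unity from Theorem 1.

In ranks close to the dimension much more precise results are known. We mention van der Kallen's group structure on orbit sets \cite{vdK}, Fasel's cancellation theorem in corank one \cite{F} and the recent papers \cite{BFL} and \cite{FY} on real and singular varieties. Our results are of a different kind, and they have clear limits. The exponent in Theorem 1 is not explicit. We do not prove ingredient 4), so we do not settle cancellation in corank one over singular affine algebras. We also do not know whether Theorem 3 holds without the root of unity; Theorem 4 does not (cf. Remark \ref{real}).

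The paper is organized as follows. Section \ref{2.1} reduces questions on orbits to smooth algebras. In Section \ref{2.2} we recall the motivic homotopy theory we need and compute the power maps of $\PP^1$. The invariant $c$ is defined in Section \ref{2.3}, and Section \ref{2.4} contains the telescope construction. The main theorems are proved in Section \ref{3}.

\section{Preliminaries}

All rings are commutative and all projective modules are finitely generated. The letter $\Lambda$ denotes one of the principal ideal domains $\Z$, $\Z[i]$ and $\Z[\omega]$, where $i^2+1=0$ and $\omega^2+\omega+1=0$. Smooth schemes are of finite type. The group $E(P\oplus R)$ is generated by the automorphisms $id+s$, where $s$ is a homomorphism $P\to R$ or $R\to P$. It acts on $Um(P\oplus R)$ on the right.

\subsection{Orbits and universal examples}\label{2.1}

Let $X=Spec(A)$ and let $P$ be a projective $A$-module of rank $r$. We denote by $Y_P$ the $X$-scheme of epimorphisms $a:P\oplus\mathcal{O}\to\mathcal{O}$, and by $Q_P$ the $X$-scheme of pairs $(a,s)$ with $s\in P\oplus\mathcal{O}$ and $a(s)=1$. Both are smooth over $X$ and pointed by the projection $\pi$ and its obvious section. The scheme $Q_P$ is affine, and $Q_P\to Y_P$ is a torsor under a vector bundle. The operation $a\mapsto a^{[m]}$ is a pointed endomorphism $\psi_m$ of $Y_P$, and $\psi_m\psi_{m'}=\psi_{mm'}$. If $P$ is free of rank $n-1$, we write $Y_n=\A^n\setminus 0$ and $Q_n$ for these schemes.

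Let $B_{r,M}$ be the scheme of idempotent $M\times M$-matrices of rank $r$. It is smooth and affine over $\Z$. Every projective module of rank $r$ with $M$ generators is a pullback of its tautological module.

\begin{Lem}\label{elementary}
Let $A$ be a smooth $\Lambda$-algebra and let $P$ be a projective $A$-module of rank $r\geq 2$. If $a(T)\in Um(P[T]\oplus A[T])$, then $a(0)$ and $a(1)$ lie in the same $E(P\oplus A)$-orbit. If $n\geq 3$ and $g(T)\in SL_n(A[T])$, then $g(0)^{-1}g(1)\in E_n(A)$.
\end{Lem}

\begin{proof}
We use three known results. First, projective $A[T]$-modules are extended from $A$ (Lindel, Popescu; cf. \cite[Section 5.2]{AHW1}). Second, $SL_n(A'[T])=SL_n(A')E_n(A'[T])$ for $n\geq 3$ whenever $A'$ is geometrically regular over a Dedekind domain with perfect residue fields (cf. \cite{Sta}). This gives the statement on matrices. Third, an automorphism $\sigma(T)$ of $P[T]\oplus A[T]$ with $\sigma(0)=id$ lies in $E(P[T]\oplus A[T])$ if it is a product of elementary matrices at every maximal ideal of $A$ (cf. \cite{BBR}).

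By the first result the kernel of $a(T)$ is extended. Hence $a(T)=a(0)\sigma(T)$ for an automorphism $\sigma(T)$ with $\sigma(0)=id$. Its determinant is $1$ because $A$ is reduced. By the other two results, $\sigma(T)$ is elementary.
\end{proof}

The next lemma is an elementary case of the observation of Bhatt and Lurie that $K$-theory is determined by its values on smooth algebras (cf. \cite[Appendix A]{EHKSY}).

\begin{Lem}\label{lifting}
Let $R$ be a $\Lambda$-algebra and let $P$ be a projective $R$-module of rank $r$. There is a surjection $A\to R$, with $A$ a filtered colimit of smooth $\Lambda$-algebras, such that $P$ lifts to $A$, all elements of $Um(P\oplus R)$ and of $SL_n(R)$ lift to $A$, and $SK_1(A)\to SK_1(R)$ is bijective.
\end{Lem}

\begin{proof}
Choose a homomorphism $\mathcal{O}(B_{r,M})\otimes\Lambda\to R$ inducing $P$. Extend it to a surjection from a polynomial algebra, and invert all elements which are mapped to $1$. The kernel $I$ of the resulting surjection $A\to R$ lies in the Jacobson radical. So any lift of an epimorphism is an epimorphism. Any lift of a matrix of determinant $1$ has determinant in $1+I$ and can be corrected by scaling a row. Finally, a matrix in $SL_n(A)$ which is congruent to the identity modulo $I$ is elementary, by Gaussian elimination and Whitehead's lemma. As elementary matrices lift, the map on $SK_1$ is injective.
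\end{proof}

\subsection{Motivic homotopy theory}\label{2.2}

We work in the homotopy theory of Morel and Voevodsky \cite{MV} over $\Lambda$ or over a smooth $\Lambda$-scheme. A space is an $\A^1$-invariant Nisnevich sheaf of homotopy types on smooth schemes, and schemes are regarded as spaces by motivic localization. We write $\Map$ and $\Map_\bullet$ for mapping spaces and $[-,-]$ and $[-,-]_\bullet$ for their sets of components. We put $\Sigma=S^1\wedge-$.

Smooth schemes are compact, and so is every space built from them by finite colimits and smash products. If $O$ is a local ring of a smooth scheme, we write $\Map(O,\cT)$ and $\Map(O[t^{\pm1}],\cT)$ for the Zariski stalks of $\cT$ and of $\cT^{\Gm}$. Since our schemes are Noetherian of finite dimension, equivalences can be checked on Zariski stalks (cf. \cite{BG}).

We use the following results of Asok, Hoyois and Wendt.

\begin{Thm}\label{AHW}
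Let $X=Spec(A)$ be smooth over $\Lambda$. Then $[X,BGL_r]$ is the set of isomorphism classes of projective $A$-modules of rank $r$, and $GL_r\to\Omega BGL_r$ is an equivalence of spaces. If $Z$ is $GL_n$, $SL_n$ or the $X$-scheme $Q_P$, then $\Map(X,Z)$ is equivalent to the simplicial set $Z(A[\Delta^\bullet])$.
\end{Thm}

\begin{proof}
The first statement is \cite[Theorem 5.2.3]{AHW1}. For the others, apply \cite[Section 2.2]{AHW2} over the base $X$ to the fiber sequences $GL_n\to\ast\to BGL_n$ and $Q_P\to BGL_r\to BGL_{r+1}$ of sheaves of groupoids. Here $BGL_r$ is pointed by $P$. The hypothesis needed there is the $\A^1$-invariance of vector bundles on smooth affine schemes. The scheme $SL_n$ is a retract of $GL_n$.
\end{proof}

Let $V$ be the vector bundle of homomorphisms $P\to\mathcal{O}$. The scheme $Y_P$ is covered by $(V\setminus 0)\times\A^1$ and $V\times\Gm$. The union of $(V\setminus 0)\times\A^1$ and $V\times\{1\}$ is contractible over $X$. Collapsing it gives a pointed equivalence
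\begin{equation}\label{thom}
Y_P\simeq Th(V)\wedge\Gm,
\end{equation}
under which $\psi_m$ is the $m$-th power map of $\Gm$. In particular, $Y_n\simeq S^{n-1}\wedge\Gm^{\wedge n}$.

Let $p_m\in[\Sigma\Gm,\Sigma\Gm]_\bullet$ be the suspension of the $m$-th power map. We write this group additively, although we do not use that it is abelian. Over a field the next proposition follows from Cazanave's work \cite{C}, as in \cite[Section 2.2]{Sy2}. Our proof uses Steinberg's computations in rank one instead (cf. \cite[Chapters 6 and 7]{Ste}).

\begin{Prop}\label{degree}
Over $\Z$ we have $p_{2m}=m\cdot p_2$. Over $\Z[i]$ and over $\Z[\omega]$ we have $p_{4m}=4m\cdot id$.
\end{Prop}

\begin{proof}
Let $A=\Lambda[t^{\pm1}]$. Let $\Gamma$ be the group of matrices $\gamma(\lambda)\in SL_2(A[\lambda])$ with $\gamma(0)=1$, taken modulo polynomial homotopies with fixed endpoints. Conjugation by $\gamma$ in $\Gamma$ coincides with conjugation by the constant matrix $\gamma(1)$; a homotopy is given by conjugation with $\gamma(\lambda+\mu(1-\lambda))$. For $s\in A$ let $x(s)$ and $y(s)$ be the paths $e_{12}(\lambda s)$ and $e_{21}(\lambda s)$. For a unit $u$ put
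\[
w(u)=x(u)y(-u^{-1})x(u),\qquad h(u)=w(u)w(1)^{-1}.
\]
Their endpoints are $\left(\begin{smallmatrix}0&u\\-u^{-1}&0\end{smallmatrix}\right)$ and $diag(u,u^{-1})$. Hence $w(u)^{-1}=w(-u)$, the element $w(u)^2$ is central, and
\[
w(u)x(s)w(u)^{-1}=y(-u^{-2}s),\qquad w(u)y(s)w(u)^{-1}=x(-u^2s).
\]
Conjugating $w(u)$ by itself gives $w(u)=y(-u^{-1})x(u)y(-u^{-1})$. It follows that
\[
w(u)w(v)w(u)^{-1}=w(u^2v^{-1}),\qquad h(u)w(v)h(u)^{-1}=w(u^2v).
\]
Put $g=h(t)$ and $z=w(t)^{-2}w(1)^2$. Then $z$ is central and $w(1)g^{-1}w(1)^{-1}=zg$. Therefore
\begin{equation}\label{steinberg}
h(t^{2m})=g^mw(1)g^{-m}w(1)^{-1}=g^{2m}z^m=h(t^2)^m.
\end{equation}

We claim that $w(1)^4=1$ if $\Lambda\neq\Z$. Over $\Z[i]$, conjugation by $h(i)$ sends the central element $w(1)^2$ to its inverse, which proves the claim. Over $\Z[\omega]$, put $u=-\omega$ and $v=-\omega^2$, so that $u+v=uv=1$. We substitute $y(-s^{-1})=x(-s)w(s)x(-s)$ for $s=u,v,1$ into $y(-u^{-1})y(-v^{-1})=y(-1)$ and obtain
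\[
w(u)x(-1)w(v)=x(u^2)w(1)x(v^2).
\]
Since $x(-1)=y(-1)w(1)^{-1}y(-1)$, the left side is $x(u^2)w(u)w(1)^{-1}w(v)x(v^2)$. So $w(u)w(1)^{-1}w(v)=w(1)$. As $w(v)=w(1)w(u)w(1)^{-1}$, this says $w(u)^2=w(1)^2$. But $w(u)=w(\omega)^{-1}$ is conjugate to $w(1)^{-1}$, because $\omega$ is a square. This proves the claim.

Conjugation by $diag(t,1)$ is an automorphism of $\Gamma$ which sends $w(1)$ to $w(t)$. Thus, if $\Lambda\neq\Z$, we get $z^2=1$, and (\ref{steinberg}) gives $h(t^{4m})=h(t)^{4m}$.

It remains to translate these identities. The standard cover identifies $\Sigma\Gm$ with $\PP^1$, so $[\Sigma\Gm,\Sigma\Gm]_\bullet$ is a subgroup of $\pi_1\Map(Spec(A),\PP^1)$. For a unit $u$, consider the path from $[1:0]$ to $[0:1]$ given by $[1:\lambda u]$ followed by $[1-\lambda:u]$. The element $p_m$ is the path for $u=t^m$ followed by the reverse of the path for $u=1$. Now let matrices act on the column $[1:0]$. On the subgroup of $\Gamma$ consisting of paths with diagonal endpoint, this gives a map to the fundamental group which is multiplicative up to the order of the factors. The element $w(-u^{-1})$ is sent to the path for $u$. Hence $p_m$ is the image of $w(-1)^{-1}w(-t^{-m})=h(t^{-m})^{-1}$. The identities above, with $t^{-1}$ in place of $t$, give the proposition.
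\end{proof}

\subsection{Rational $K$-theory and the invariant $c$}\label{2.3}

For every ring $R$ we have $SK_1(R)\otimes\Q=\bigoplus_{n\geq2}K_1(R)^{(n)}$. If $R$ is regular and $j\geq1$, the natural map $\pi_jSL(R[\Delta^\bullet])\to K_{j+1}(R)$ is bijective (cf. \cite[Chapter IV, Sections 5 and 11]{W}).

On smooth $\Lambda$-schemes the weight decomposition is induced by a decomposition $KGL_\Q\simeq\bigoplus_{n}\Sigma^{2n,n}H$. Here $H$ is Beilinson's motivic cohomology spectrum. It is an oriented ring spectrum with $H^{p,q}(X)=K_{2q-p}(X)^{(q)}$ (cf. \cite{R} and \cite[Section 14]{CD}). We put $\cK_n=\Omega^\infty\Sigma^{2n-1,n}H$, so that
\[
\pi_j\Map(X,\cK_n)=K_{j+1}(X)^{(n)}.
\]
Let $ch_n:SL_N\to\cK_n$ be the weight $n$ component of the class of the tautological matrix.

Let $P$ have rank $r=n-1$ over a smooth affine scheme $X$. By (\ref{thom}), the product of the Thom class of $V$ and the class $[t]\in H^{1,1}(\Gm)$ is a class $u_P\in H^{2n-1,n}(Y_P)$. The cohomology of $Y_P$ relative to its basepoint is a free $H^{\ast,\ast}(X)$-module on $u_P$, and $\psi_m^\ast u_P=m\,u_P$.

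\begin{Def}
Let $R$ be a ring, $P$ a projective $R$-module of rank $r$ and $a\in Um(P\oplus R)$. Choose a presentation of $P$ by an idempotent matrix and a section of $a$. These choices give a morphism from $Spec(R)$ to the scheme $Q_{\mathcal P}$ of the tautological module $\mathcal P$ on $B_{r,M}$. We define $c(a)\in K_1(R)^{(r+1)}$ as the pullback of $u_{\mathcal P}$.
\end{Def}

\begin{Lem}\label{invariant}
The class $c(a)$ does not depend on the choices, is natural in $R$ and is constant on $E(P\oplus R)$-orbits. Moreover, $c(a_0,xy)=c(a_0,x)+c(a_0,y)$.
\end{Lem}

\begin{proof}
In each assertion the data involved are parametrized by a smooth affine $\Z$-scheme. So we may assume that $X=Spec(R)$ is smooth. Then $c(a)=a^\ast u_P$, by the naturality of Thom classes. Elementary automorphisms are homotopic to the identity, so they preserve $c$.

For the last assertion let $Z\subset X$ be the zero locus of $a_0$. It is contained in the open set $U$ on which $x$ and $y$ are invertible. By (\ref{thom}), $c(a_0,x)$ is the image of the product of $[x]$ with the pullback of the Thom class under
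\[
H_Z^{2r+1,r+1}(U)=H_Z^{2r+1,r+1}(X)\to H^{2r+1,r+1}(X).
\]
Since $[xy]=[x]+[y]$, the formula follows.
\end{proof}

\subsection{Inverting the power operations}\label{2.4}

In this section $\Lambda$ is $\Z[i]$ or $\Z[\omega]$.

\begin{Def}
A space $\cT$ is called $\psi$-local if $t\mapsto t^m$ induces an equivalence $\cT^{\Gm}\to\cT^{\Gm}$ for all $m\geq1$. A map $f$ is called a $\psi$-equivalence if $\Map(f,\cT)$ is an equivalence for all $\psi$-local $\cT$.
\end{Def}

If $\cT$ is $\psi$-local, then so is $\cT^{\mathcal X}$ for every space $\mathcal X$. Hence $\psi$-equivalences are stable under finite products. They are also stable under colimits. A pointed $\psi$-equivalence induces an equivalence on pointed mapping spaces into any pointed $\psi$-local space.

\begin{Lem}\label{criterion}
Let $\cT$ be a pointed space with the following two properties:
\begin{itemize}
\item[(a)] $\Map(O[t^{\pm1}],\cT)$ is connected for every local ring $O$ of a smooth scheme.
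\item[(b)] $[\Sigma\mathcal X,\cT]_\bullet$ is a $\Q$-vector space for every compact pointed space $\mathcal X$.
\end{itemize}
Then $\cT$ is $\psi$-local.
\end{Lem}

\begin{proof}
The power maps commute with one another, so we may assume that $4$ divides $m$. By (a), it suffices to consider the groups $\pi_j\Map(O[t^{\pm1}],\cT)$, $j\geq1$, at the basepoint. Evaluation at $t=1$ is a split surjection onto $\pi_j\Map(O,\cT)$, and our map acts as the identity on this quotient. The kernel is the colimit of the groups $[S^j\wedge\Gm\wedge U_+,\cT]_\bullet$ over the neighborhoods $U$. By Proposition \ref{degree}, our map acts on it as multiplication by $m$, which is bijective by (b).
\end{proof}

\begin{Lem}\label{connected}
For every local ring $O$ of a smooth scheme, $\Map(O[t^{\pm1}],SL_n)$ is connected.
\end{Lem}

\begin{proof}
By Theorem \ref{AHW}, we have to connect a matrix $g\in SL_n(O[t^{\pm1}])$ to the identity. Over the residue field $g$ is elementary, since the Laurent polynomial ring over a field is Euclidean. So we may assume that $g$ reduces to the identity. The vector bundle on $\PP^1_O$ with transition matrix $g$ is then trivial on the closed fiber, and hence trivial. Thus $g=g_+(t)g_-(t^{-1})$ with $g_\pm\in GL_n(O[T])$. The path $g_+(\lambda t)g_-(\lambda t^{-1})$ has determinant $1$ and connects $g$ to an element of $SL_n(O)=E_n(O)$.
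\end{proof}

Let $n\geq2$ and $k_n=4\cdot(n-1)!$. Let $\rho:SL_n\to Y_n$ be the last row. Suslin's theorem, applied to the coordinate ring of $Q_n$, gives a morphism $\beta_n:Q_n\to SL_n$ whose last row is $a^{[k_n]}$. After multiplying on the left by the inverse of its value at the basepoint, we may assume that $\beta_n$ is pointed. We regard it as a map of spaces $Y_n\to SL_n$.

If $4$ divides $m$, then $\psi_m=m\cdot id$ on the suspension $Y_n$, by Proposition \ref{degree}. The two group structures on $[Y_n,SL_n]_\bullet$ agree. Therefore
\begin{equation}\label{suslin}
\rho\beta_n=\psi_{k_n},\qquad \beta_n\psi_m=\beta_n^m\quad\text{if }4\mid m,
\end{equation}
where $\beta_n^m$ is the pointwise power. We define two telescopes:
\begin{align*}
\cS_n&=\mathrm{colim}\,\big(Y_n\xrightarrow{\psi_4}Y_n\xrightarrow{\psi_8}Y_n\xrightarrow{\psi_{12}}\cdots\big),\\
SL_n^{\Q}&=\mathrm{colim}\,\big(SL_n\xrightarrow{g\mapsto g^2}SL_n\xrightarrow{g\mapsto g^3}\cdots\big).
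\end{align*}
Let $\iota_n:Y_n\to\cS_n$ be the inclusion of the first term.

\begin{Prop}\label{local}
For $n\geq2$, the spaces $\cS_n$, $SL_n^\Q$ and $\cK_n$ satisfy the conditions of Lemma \ref{criterion}. In particular, they are $\psi$-local.
\end{Prop}

\begin{proof}
For $SL_n^\Q$, condition (a) follows from Lemma \ref{connected}, and (b) holds because $[\Sigma\mathcal X,SL_n^\Q]_\bullet=[\Sigma\mathcal X,SL_n]_\bullet\otimes\Q$. For $\cK_n$, condition (b) is clear, and (a) holds because $SK_1(O[t^{\pm1}])=0$.

By (\ref{suslin}), sufficiently long composites of the transition maps of $\cS_n$ factor through $SL_n$. This gives (a) and shows that $[\Sigma\mathcal X,\cS_n]_\bullet$ is abelian. For $\alpha\in[\Sigma\mathcal X,Y_n]_\bullet$ and $4\mid m$ we have
\[
\psi_m\psi_{k_n}\alpha=\rho\beta_n\psi_m\alpha=\rho\circ(m\cdot\beta_n\alpha)=m\cdot\psi_{k_n}\alpha.
\]
So $\psi_m$ acts on $[\Sigma\mathcal X,\cS_n]_\bullet$ as multiplication by $m$. It acts bijectively by the construction of $\cS_n$. This proves (b).
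\end{proof}

\begin{Prop}\label{theta}
The maps $\iota_n$ are $\psi$-equivalences. So is the product of matrices
\[
\Theta_N=\beta_2\beta_3\cdots\beta_N:Y_2\times\dots\times Y_N\to SL_N,
\]
where $SL_n$ is embedded in the upper left corner of $SL_N$.
\end{Prop}

\begin{proof}
Let $Z$ be a smooth scheme with a function $f$. Suppose that $Z$ has a finite open cover all of whose intersections have the form $U\times\A^1$ or $U\times\Gm$, with $f$ the second projection. Let $Z'=\{(z,t)\in Z\times\A^1: f(z)=t^k\}$. Over each intersection, $Z'\to Z$ is the $k$-th power map of the second factor. Hence $Z'$ is smooth, and $Z'\to Z$ is a $\psi$-equivalence by Zariski descent.

This applies to $Z=Y_n$ with its last coordinate and its standard cover. So every $\psi_k$ is a $\psi$-equivalence, and therefore $\iota_n$ is one.

It also applies to $Z=SL_N$, with $f(g)=g_{NN}$ and the cover by the sets $\{g_{Nj}\neq0\}$. Indeed, consider the intersection of these sets over $j\in J$. If $N\in J$, right multiplication by $diag(1,\dots,1,t^{-1},t)$ splits off a factor $\Gm$. If $N\notin J$, choose $j\in J$; adding $\lambda/g_{Nj}$ times the $j$-th column to the last one splits off a factor $\A^1$.

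Take $k=k_N$. The morphism $Z'\to Y_N$, $(g,t)\mapsto(g_{N1},\dots,g_{N,N-1},t)$, is a torsor under the group of matrices in $SL_N$ with last row $(0,\dots,0,1)$. As a scheme this group is $SL_{N-1}\times\A^{N-1}$. The pullback of the torsor to $Q_N$ is trivialized by $\beta_N$. So $Z'$ is equivalent to $SL_{N-1}\times Q_N$, and the map $(g,q)\mapsto g\beta_N(q)$ from this product to $SL_N$ is a $\psi$-equivalence. We conclude by induction on $N$.
\end{proof}

\section{Results}\label{3}

We begin by identifying the telescopes. Let $\Lambda$ be $\Z[i]$ or $\Z[\omega]$. By Propositions \ref{local} and \ref{theta}, there is a pointed map
\[
\varrho=(\varrho_2,\dots,\varrho_N):SL_N\to\cS_2\times\dots\times\cS_N\quad\text{with}\quad\varrho\,\Theta_N=\iota_2\times\dots\times\iota_N,
\]
and $\varrho$ is a $\psi$-equivalence.

Let $u$ be the class $u_P$ for $P$ free of rank $n-1$. Put $M_l=4^l\,l!$. The classes $u/M_l$ on the successive terms of $\cS_n$ are compatible with the transition maps. After a choice of homotopies they define a pointed map $\bar u:\cS_n\to\cK_n$ with $\bar u\iota_n=u$. Its effect on homotopy groups does not depend on that choice.

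\begin{Thm}\label{rational}
Let $\Lambda$ be $\Z[i]$ or $\Z[\omega]$ and let $2\leq n\leq N$.
\begin{itemize}
\item[(a)] The map $\bar u:\cS_n\to\cK_n$ is an equivalence.
\item[(b)] There is a rational number $\lambda_n\neq0$ with $ch_n=\lambda_n\,\bar u\varrho_n$ on $SL_N$. The class of $\beta_n$ in $K_1(Q_n)\otimes\Q$ is $\lambda_nu$. For $j>N$ we have $ch_j=0$ on $SL_N$.
\item[(c)] The map $SL_N\to SL_N^\Q$ factors, as a pointed map, through $\varrho$.
\end{itemize}
\end{Thm}

\begin{proof}
Part (c) holds because $\varrho$ is a $\psi$-equivalence and $SL_N^\Q$ is $\psi$-local.

(b) The weight $j$ component of the class of $\beta_n$ vanishes at the basepoint. So it lies in $H^{2(j-n),j-n}(\Lambda)\cdot u=K_0(\Lambda)^{(j-n)}\cdot u$. This group is $\Q u$ for $j=n$ and zero otherwise. Hence the class of $\beta_n$ is $\lambda_nu$ for some $\lambda_n\in\Q$. Classes in $K_1$ are additive, so $ch_n\Theta_N$ is $\lambda_n$ times the pullback of $u$ from the $n$-th factor, and $ch_j\Theta_N=0$ for $j>N$. Since $\Theta_N$ is a $\psi$-equivalence and the targets are $\psi$-local, both formulas follow.

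If $\lambda_n$ were zero, then $ch_n$ would vanish on every $SL_N$. So $K_1(A)^{(n)}$ would vanish for every smooth $\Lambda$-algebra $A$. This contradicts $u\neq0$.

(a) The stalks of both spaces are connected by Proposition \ref{local}. So we must show that, for $j\geq1$, the map of $\Q$-vector spaces
\[
\bar u:\pi_j\Map(O,\cS_n)\to K_{j+1}(O)^{(n)}
\]
is bijective. By Theorem \ref{AHW}, $\mathrm{colim}_N\,\pi_j\Map(O,SL_N)=K_{j+1}(O)$, and $ch_n$ induces the projection to weight $n$. Together with (b), this proves surjectivity.

Now let $x$ lie in the kernel. After replacing $x$ by a positive multiple, we may assume that $x=\iota_n\alpha$ with $\alpha\in\pi_j\Map(O,Y_n)$. By (b), the image of $\beta_n\alpha$ in $K_{j+1}(O)\otimes\Q$ is $\lambda_nu(\alpha)=0$. So $\beta_n\alpha$ has finite order in $\pi_j\Map(O,SL_N)$ for large $N$. Therefore $x=\varrho_n\beta_n\alpha$ has finite order, and $x=0$.
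\end{proof}

Together with Lemma \ref{invariant}, the next result proves Theorem 3.

\begin{Thm}\label{classification}
Let $R$ be an algebra over $\Z[i]$ or $\Z[\omega]$, and let $P$ be a projective $R$-module of rank $r\geq2$. For $a,b\in Um(P\oplus R)$ we have $c(a)=c(b)$ if and only if $a^{[N]}\in b^{[N]}E(P\oplus R)$ for some $N\geq1$. Every element of $K_1(R)^{(r+1)}$ has a positive multiple of the form $c(a)$.
\end{Thm}

\begin{proof}
The ``if'' part follows from Lemma \ref{invariant}. For the rest, Lemma \ref{lifting} and a passage to the limit allow us to assume that $X=Spec(R)$ is smooth.

Over $X$, form the telescope $\cS_P$ of $Y_P$ along $\psi_4,\psi_8,\dots$. The classes $u_P/M_l$ define a map $\cS_P\to\cK_{r+1}$. On a stalk $P$ is free, and the map on homotopy groups is the one in Theorem \ref{rational}(a). Hence it is an equivalence.

By Theorem \ref{AHW} and Lemma \ref{elementary}, the set of homotopy classes of sections of $Y_P$ is $Um(P\oplus R)/E(P\oplus R)$. We obtain a bijection
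\[
\mathrm{colim}_l\;Um(P\oplus R)/E(P\oplus R)\xrightarrow{\ \cong\ }K_1(R)^{(r+1)},
\]
where the transition maps are power operations and the map on the $l$-th term is $c/M_l$. Both assertions follow.
\end{proof}

By Theorem \ref{rational}(b), the case of a free module has a simple form: for $n\geq3$, a unimodular row $a$ of length $n$ has a power $a^{[N]}$ which is a row of a matrix in $E_n(R)$ exactly when its Suslin completion $\beta_n(a,s)$ has finite order in $K_1(R)$.

In rank $2$ we can compare $c$ with the generalized Vaserstein symbol $V_{\theta_0}$ of \cite{Sy1}.

\begin{Kor}\label{vaserstein}
Let $R$ be an algebra over $\Z[i]$ or $\Z[\omega]$, and let $P_0$ be a projective $R$-module of rank $2$ with a trivialization $\theta_0$ of its determinant. If $V_{\theta_0}(a)-V_{\theta_0}(b)$ has finite order, then $a^{[N]}\in b^{[N]}E(P_0\oplus R)$ for some $N\geq1$.
\end{Kor}

\begin{proof}
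The symbol takes values in a group generated by triples $[P,g,f]$, with $f$ and $g$ alternating isomorphisms. The assignment $[P,g,f]\mapsto[g^{-1}f]$ is a natural homomorphism from this group to $K_1(R)$. By Theorem \ref{classification}, it suffices to show that the weight $3$ component of the image of $V_{\theta_0}(a)$ is a fixed nonzero multiple of $c(a)$.

In the universal example this component vanishes at the basepoint, so it is a rational multiple of $u_{P_0}$. The coefficient can be computed over a complex point of the base. There the symbol is given by Vaserstein's isomorphism between $Q_3$ and the variety of alternating $4\times4$-matrices of Pfaffian $1$. Let $J$ be one such matrix. The map $g\mapsto g^tJg$ of $SL_4(\mathbb{C})$ factors through this variety, and it induces multiplication by $2$ on $\pi_5SL_4(\mathbb{C})=\pi_5SL(\mathbb{C})=\Z$. So the class of Vaserstein's matrix is rationally nonzero. It has weight $3$, by the argument in the proof of Theorem \ref{rational}(b). Hence the coefficient is nonzero.
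\end{proof}

\begin{Thm}\label{matrices}
Let $R$ be an algebra over $\Z[i]$ or $\Z[\omega]$ and let $n\geq3$. If the class of $g\in SL_n(R)$ in $K_1(R)$ has finite order, then a power of $g$ lies in $E_n(R)$. The image of $SL_n(R)$ in $K_1(R)\otimes\Q$ spans $\bigoplus_{j=2}^nK_1(R)^{(j)}$.
\end{Thm}

\begin{proof}
By Lemma \ref{lifting} we may assume that $X=Spec(R)$ is smooth. By Theorem \ref{rational}(a) and (b), the map $\varrho\circ g$ is null-homotopic. By (c), $g$ becomes null-homotopic in $SL_n^\Q$. So some power of $g$ is null-homotopic in $SL_n$, and this power is elementary by Theorem \ref{AHW} and Lemma \ref{elementary}.

By Theorem \ref{rational}(b), the image has no component of weight greater than $n$. For $2\leq j\leq n$, part (a) shows that every element of $K_1(R)^{(j)}$ has a positive multiple of the form $q^\ast u$ with $q:X\to Q_j$. The matrix $\beta_j(q)$ has class $\lambda_jq^\ast u$.
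\end{proof}

\begin{Rem}\label{real}
\normalfont
Theorem \ref{matrices} fails for the coordinate ring $R$ of the real $3$-sphere. Regard the sphere as the group of unit quaternions $q$, and let $g\in SL_4(R)$ be the map $x\mapsto qxq$. It is the commutator of left multiplication by $q$ and quaternionic conjugation, so it vanishes in $K_1(R)$. The first column of $g^m$ is $q^{2m}$, which has degree $2m$. So no positive power of $g$ is elementary.
\end{Rem}

We now return to the base $\Z$. The following lemma uses a geometric transfer in the style of \cite{Mo}.

\begin{Lem}\label{vanishing}
Let $r\geq1$ and let $W$ be a smooth scheme over $\Z[1/2]$ or over $\Z[1/3]$. For every $\alpha\in[Y_{r+1}\wedge W_+,GL_r]_\bullet$ there is an $m\geq1$ with $\alpha\psi_m=0$.
\end{Lem}

\begin{proof}
The space $\Gm$ is discrete and $Y_{r+1}$ is a suspension. So we may replace $GL_r$ by $SL_r$ and assume that $r\geq2$. Let $f$ be $X^2+1$ in the first case and $X^2+X+1$ in the second. Let $W'\subset\A^1_W$ be its zero scheme. Then $W'$ is finite \'etale over $W$, and it is smooth over $\Z[i]$ or $\Z[\omega]$.

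We first show that $G=[Y_{r+1}\wedge W'_+,SL_r]_\bullet$ is a torsion group. By Theorem \ref{rational}, the map
\[
G\to[Y_{r+1}\wedge W'_+,SL_r^\Q]_\bullet=G\otimes\Q
\]
factors through
\[
\prod_{j=2}^r[Y_{r+1}\wedge W'_+,\cK_j]_\bullet=\prod_{j=2}^rK_0(W')^{(j-r-1)}.
\]
This product vanishes, because all the weights are negative. So $G$ is torsion.

Put $T=\A^1/(\A^1\setminus0)\simeq\Sigma\Gm$. By (\ref{thom}) we can write $Y_{r+1}\simeq\mathcal Y\wedge T$ in such a way that $\psi_m$ is induced by $X\mapsto X^m$. The collapse map $\PP^1\to\PP^1/(\PP^1\setminus0)=T$ is an equivalence, where $\PP^1$ is pointed by $\infty$. The polynomials $X^2$ and $f$ are homotopic through monic polynomials. Hence the endomorphism $\psi_2$ of $T\wedge W_+$ is represented by
\[
\PP^1\wedge W_+\longrightarrow\A^1_W/(\A^1_W\setminus W')\xrightarrow{\ f\ }T\wedge W_+.
\]
Over $W'$ the polynomial $f$ has two disjoint roots. Let $\Delta\subset\A^1_{W'}$ be the tautological one, and let $U\subset\A^1_{W'}$ be the complement of the other. By Nisnevich excision, $U/(U\setminus\Delta)\simeq\A^1_W/(\A^1_W\setminus W')$. Therefore the second arrow factors through the projection $T\wedge W'_+\to T\wedge W_+$.

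Consequently $\alpha\psi_2=\alpha|_{W'}\circ\tau$ for a map $\tau:Y_{r+1}\wedge W_+\to Y_{r+1}\wedge W'_+$. Precomposition with $\tau$ is a homomorphism, because $SL_r$ is a group. So $\alpha\psi_2$ has some finite order $e$. By the first assertion of Proposition \ref{degree}, $\alpha\psi_{2e}=e\cdot\alpha\psi_2=0$.
\end{proof}

\begin{Thm}\label{completion}
For all $M\geq r\geq1$ there is an integer $N\geq1$ with the following property. For every commutative ring $R$, every projective $R$-module $P$ of rank $r$ with $M$ generators and every $a\in Um(P\oplus R)$, there is an automorphism $\varphi\in SL(P\oplus R)$ with $a^{[N]}=\pi\varphi$.
\end{Thm}

\begin{proof}
It suffices to treat the universal example. So let $P$ be the tautological module on $B=B_{r,M}$, and let $a$ be the tautological epimorphism on $Q_P$. We work with pointed spaces over $B$, and we point $BGL_r$ by $P$. The kernel of $a$ defines a pointed map $\kappa:Y_P\to BGL_r$. For an open set $U\subset B$ put
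\[
\mathcal M(U)=\Map_\bullet(Y_P|_U,BGL_r|_U).
\]
We claim that $\kappa\psi_N$ is trivial in $\pi_0\mathcal M(B)$ for some $N$.

Cover $B$ by finitely many open sets $V_1,\dots,V_s$, on each of which $P$ is free and one of $2$ and $3$ is invertible. By Suslin's theorem, $\psi_{r!}$ lifts over $V_l$ to a pointed map $Y_P\to GL_{r+1}$. The composite $GL_{r+1}\to Y_P\to BGL_r$ is null as a pointed map. So $\kappa\psi_{r!}$ is trivial over each $V_l$.

Suppose that $\kappa\psi_N$ is trivial over $U=V_1\cup\dots\cup V_{l-1}$, with $N$ a multiple of $r!$. Then it is trivial over $V_l$ as well. Choose null-homotopies over $U$ and over $V_l$. Over $W=U\cap V_l$ they differ by an element
\[
\alpha\in\pi_1\mathcal M(W)\cong[Y_{r+1}\wedge W_+,GL_r]_\bullet.
\]
This isomorphism comes from Theorem \ref{AHW} and a trivialization of $P$, and it is compatible with the power operations. If we precompose both null-homotopies with $\psi_m$, their difference becomes $\alpha\psi_m$. By Lemma \ref{vanishing}, it vanishes for a suitable $m$. Since $\mathcal M(U\cup V_l)$ is the homotopy pullback of $\mathcal M(U)$ and $\mathcal M(V_l)$ over $\mathcal M(W)$, the map $\kappa\psi_{Nm}$ is trivial over $U\cup V_l$. The claim follows by induction.

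The scheme $Q_P$ is smooth and affine. By Theorem \ref{AHW}, the kernel of $a^{[N]}$ is therefore isomorphic to the pullback of $P$. Together with a section of $a^{[N]}$, such an isomorphism gives an automorphism $\varphi'$ with $a^{[N]}=\pi\varphi'$. Let $\varphi_0$ be its restriction to the basepoint, pulled back to $Q_P$. Then $\pi\varphi_0=\pi$, so $\varphi=\varphi_0^{-1}\varphi'$ also satisfies $a^{[N]}=\pi\varphi$. As $r\geq1$, every unit on $Q_P$ comes from $B$. Since $\varphi$ is the identity at the basepoint, its determinant is $1$.
\end{proof}

\begin{Kor}\label{cancel}
Let $P$ and $Q$ be projective modules over a commutative ring $R$ with $P\oplus R^k\cong Q\oplus R^k$. There is a tower $R=R_0\subset\dots\subset R_k$ with $R_{j+1}=R_j[x]/(x^{N_j}-a_j)$ such that $P\otimes_RR_k\cong Q\otimes_RR_k$. If every element of $R$ has an $N$-th root for every $N$, then $P\cong Q$.
\end{Kor}

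\begin{proof}
By induction it suffices to treat $k=1$. Then $Q$ is the kernel of some $a=(a_0,a_R)\in Um(P\oplus R)$. Write $R$ as a finite product of rings over which $P$ has constant rank; where the rank is $0$, both modules vanish. Let $N$ be a common multiple of the exponents given by Theorem \ref{completion} for the other factors. Over $R_1=R[x]/(x^N-a_R)$ we have $a=(a_0,x)^{[N]}$. So the kernel of $a$ becomes isomorphic to $P$ over $R_1$. If $a_R$ has an $N$-th root in $R$, the same argument applies over $R$ itself.
\end{proof}

\end{document}
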